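# Explicit codes for insertions, deletions and bursts with optimal redundancy at every error rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct binary codes that correct $k$ insertions, deletions and substitutions with $O(k\log(n/k))$ redundant bits, for every $k\le n/2$. Encoding and decoding take deterministic polynomial time. In particular, an $\varepsilon$ fraction of edits can be corrected at rate $1-O(\varepsilon\log(1/\varepsilon))$. This is optimal up to the constant and improves the rate $1-O(\varepsilon\log^2(1/\varepsilon))$ of Cheng, Jin, Li and Wu and of Haeupler. More generally, we correct $k$ bursts of total length $T$ with redundancy $O(k\log(n/k)+T)$, which is again of optimal order. We also improve deterministic document exchange from $O(k\log^2(n/k))$ bits to $O(k\log(n/k)\log\log(n/k))$ bits.

## 1. Introduction

A *$(t,s)$-burst* replaces $t$ consecutive bits by $s$ arbitrary bits. Its *length* is $t+s$. An *edit* is a single insertion, deletion or substitution. Logarithms are binary. *Efficient* means deterministic polynomial time with an absolute exponent.

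Sun, Lu, Zhang and Ge [1] correct one burst of constant length with optimal redundancy; see also [2]. We ask for efficient codes of optimal order of redundancy for any number of bursts, of any lengths.

Suppose a code with $n$ message bits corrects $k$ bursts of total length $T$, where $2k\le T\le n$. It corrects $k$ substitutions, so the Hamming bound forces redundancy at least $\frac12k\log(2n/k)$. It survives deletion of its first $T$ bits, so its redundancy is also at least $T$. For $k$ edits, greedy codes attain $O(k\log(2n/k))$ [3], but they are not efficient.

### Previous results

To our knowledge, the best efficient constructions were as follows.

- **Edits.** After earlier work including [4, 5], Cheng, Jin, Li and Wu [6] and Haeupler [7] obtained redundancy $O(k\log^2(n/k))$. The paper [6] also obtains $O(k\log n)$. Thus the optimal order was known for $k\le n^{1-\Omega(1)}$, but not for a small constant fraction of errors.
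- **Bursts.** The codes of [8] have redundancy $O(k\log n\log\log\log n+T)$. They also correct block transpositions, which we do not consider.
- **Document exchange** [11]. Alice holds $x$ and sends one message to Bob, who holds a string within $k$ edits of $x$ and must recover $x$. The best deterministic protocols send $O(k\log^2(n/k))$ bits [6, 7]. The optimal $O(k\log(n/k))$ is known for randomized protocols [7].

For fixed $k$, redundancy $2k\log n+O_k(1)$ is achievable in time $n^{O(k)}$ [9], and codes with redundancy $(2k-1+o(1))\log n$ exist [10]. We do not improve these leading constants.

### New results

**Theorem 1.** For all $1\le k\le n$ and $0\le T\le n$, there is an efficiently encodable and decodable binary code with $n$ message bits and redundancy
$$O\big(k\log(2n/k)+T\big)$$
that corrects any sequence of at most $k$ bursts of total length at most $T$.

Take $k=\lceil2\varepsilon n\rceil$ and $T=2k$, with $1/n\le\varepsilon\le\varepsilon_0$ for a small absolute constant $\varepsilon_0$. This gives efficient binary codes of rate $1-O(\varepsilon\log(1/\varepsilon))$ that correct an $\varepsilon$ fraction of edits.

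**Theorem 2.** For all $1\le k\le n$, there is an efficient deterministic document exchange protocol for $n$-bit strings and $k$ edits with message length
$$O\big(k\log(2n/k)\log\log(4n/k)\big).$$

All implied constants are absolute.

### Method

The protocols of [6, 7], following Irmak, Mihaylov and Suel [12], run $\log(n/k)$ rounds of exact error correction. Each round costs about $k\log(n/k)$ bits. Our main tool, Proposition 7, runs $O(\log(n/k))$ rounds of *approximate* correction, each costing $O(k)$ bits, and then corrects exactly once. In each round, a small parity table lets Bob halve the error of his current alignment by dynamic programming. The iteration is in the spirit of model-based compressed sensing [21].

We make the tables deterministic by building them on monotone expanders [13]. Every obstruction is then a long monotone chain of unlikely events, and the method of conditional expectations excludes such chains. This extends the self-matching condition of [6]. Masking the message and linking short unique substrings also come from [6].

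Theorem 2 needs one more idea: a dictionary of frequent substrings whose frequency threshold increases with the scale. One edit changes this dictionary at very few scales.

## 2. Preliminaries

### 2.1 Known tools

Schulman and Zuckerman [4] give efficient asymptotically good binary codes for insertions and deletions. By padding, these encode $m$ bits into $O(m+t)$ bits and correct $t$ insertions and deletions.

The next lemma is standard. We include a proof because we need all parameter values.

**Lemma 3 (Hamming sketches).** A vector of $m$ symbols, each of $b\ge1$ bits, has an efficiently computable sketch of $O(t(b+\log(2+m/t)))$ bits with the following property. The vector is efficiently recoverable from the sketch and any vector differing from it in at most $t$ symbols.

*Proof.* Let $r$ be the least power of two with $r\ge16+m/t$. Split the symbols into elements of $\mathbb F_{r^2}$ and send syndromes. It suffices to find an efficient linear code over $\mathbb F_{r^2}$ of length at least $m$, with $O(t)$ checks, that corrects $t$ errors. If $t<r$, then $m\le r^2$ and a Reed–Solomon code works.

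Otherwise choose $j\ge1$ with $r^j\le t<r^{j+1}$, and a power of two $h\le r$ with $t\le hr^j\le2t$. The Garcia–Stichtenoth tower [14] has the following properties:

- Its field $F_i$ has genus at most $r^i$ and has $r^i(r-1)$ rational places that split completely in the tower.
- The place at infinity is totally ramified.
- The Galois group of $F_{i+1}/F_i$ consists of the translations of the last coordinate by $\mathbb F_r$.

Let $F$ be the fixed field of a subgroup of index $h$ in $\mathrm{Gal}(F_{j+1}/F_j)$. It has $hr^j(r-1)\ge m$ evaluation places. By Riemann–Hurwitz its genus is at most $2t+1$. Use $L((8t+3)P_\infty)$ as the space of checks. The basic algorithm [16] corrects $t$ errors by linear algebra, given the evaluation codes of $L(sP_\infty)$ for $s\le8t+3$.

The one-point codes of $F_{j+1}$ are efficiently computable [15]. The required codes of $F$ are their subcodes invariant under the chosen translations, because evaluation is injective when $8t+3<hr^j(r-1)$. ∎

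Bourgain and Yehudayoff [13] prove the following. There are constants $d$ and $c>0$ such that, for every sufficiently large $Q$, one can efficiently construct $d$ strictly increasing partial maps $\psi_i:[Q]\to[Q]$ with
$$\Big|\bigcup_i\psi_i(S)\Big|\ge(1+c)|S|\qquad\text{whenever }|S|\le Q/2.$$

**Lemma 4.** For every $E\ge2$ there is a power of two $D$, with $E\le D\le E^{O(1)}$, such that the following holds for all $Q$ above an absolute constant. One can efficiently construct $D$ permutations of $[Q]$, each a union of at most $D$ increasing partial maps, whose average permutation matrix $A$ satisfies $\|Av\|_2\le\|v\|_2/E$ for all $v\perp\mathbf 1$.

*Proof.* Extend each $\psi_i$ to a permutation by mapping the complement of its domain increasingly onto the complement of its image. Add the inverses. Add identity maps until they form at least half of the list and its size is a power of two. By Cheeger's inequality this is a constant-degree spectral expander. Now take all products of a suitable length $a=O(\log E)$. Each is a union of at most $2^a$ increasing partial maps. ∎

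### 2.2 Parameters

Both theorems reduce to the following setting. We are given $n$ and $k_0$, with $n/k_0$ above a large absolute constant.

Let $E$ be the power of two with $n/(8k_0)<E\le n/(4k_0)$. Take $D$ from Lemma 4, and fix an absolute integer $C_0$ such that $E^{C_0}\ge(ED)^{1000}$.

- If $n\ge E^{2C_0}$, put $W=E^{C_0}$. Let $N$ be the least multiple of $E$ with $NW\ge n$, and put $K=NW/E$. Here $N\ge W$.
- Otherwise put $W=E^{2C_0}$, $N=1$ and $K=4k_0$.

In both cases $4k_0\le K\le16k_0$ and $N\le K$. Let $\ell$ be the power of four with $4\log W\le\ell<16\log W$. Then $\ell\ge\log(2n/k_0)$ and $\ell=O(\log(2n/k_0))$. Exhaustive search over $O(\ell)$ bits is therefore efficient.

Alice holds $x\in\{0,1\}^{NW}$, divided into *cells* $x_1,\dots,x_N$ of length $W$.

### 2.3 Alignments

An *alignment with $r$ bursts of width $\omega$* is a pair of factorizations
$$x=a_0d_1a_1\cdots d_ra_r,\qquad y=a_0e_1a_1\cdots e_ra_r,\qquad |d_i|,|e_i|\le\omega .$$
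Bob holds a string $y$ with $|y|\le2NW$ that has such an alignment with $r\le K$. We use $\omega=\ell$ for Theorem 1 and $\omega=1$ for Theorem 2. Let $d(z,z')$ be the least number of bursts of width $\omega$ that transform $z$ into $z'$. This is a metric.

An interval of $x$ or $y$ is *intact* if it lies within one $a_i$. It then has a *twin* in the other string. We use two elementary facts.

**(A1)** Among disjoint intervals of length at least $\omega$ in either string, at most $2r$ are not intact.

**(A2)** Cuts in one string induce cuts in the other, in the same order, so that corresponding pieces are aligned. A cut strictly inside a burst splits it into two bursts. Hence, after $m$ cuts, the pieces have at most $r+m$ bursts in total. If the cuts are at least $\omega$ apart, the total is at most $2r$.

## 3. Excluding long chains of unlikely events

Assume $N>1$. Let $\xi_1,\dots,\xi_N$ be independent *seeds*, each uniform on a given list of polynomial size.

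A *family* is a set of efficiently decidable events, indexed by some of the tuples
$$(\alpha,\beta,v)\in[N]^2\times\{0,\dots,NE\}^8 .$$
The event with this index depends only on $\xi_\alpha$ and $\xi_\beta$. We allow $\alpha=\beta$, and set unused coordinates to zero. A *chain* is a sequence of events in one family along which $\alpha$ and $\beta$ strictly increase and no coordinate of $v$ decreases.

**Lemma 5.** Given at most $W$ families of events, each event having probability at most $6W^{-1/3}$, one can efficiently choose the seeds so that every chain of occurring events has length at most $NW^{-1/100}$.

*Proof.* Fix the seeds one at a time. Let $p(e)$ be the probability of $e$ conditional on the seeds fixed so far, and put
$$\Psi=\sum_{\text{families}}\ \sum_{\text{chains }\mathcal C}\ \prod_{e\in\mathcal C}2\sqrt{p(e)} .$$
A family has at most $\binom{2NE}{m}^{10}$ chains of length $m$, since each of the ten coordinates is monotone and $m\le N$. With $\theta=1.2\,W^{-1/60}$, the initial value therefore satisfies
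$$\Psi_0\le W\sum_m\Big(\tbinom{2NE}{m}\theta^m\Big)^{10}\le W(1+\theta)^{20NE}.$$

A seed affects at most two events of any chain. By Cauchy–Schwarz, revealing the next seed does not increase the expectation of any product. So some value of that seed does not increase $\Psi$.

Each $p(e)$ is computable by enumeration. Dynamic programming over the last event of a chain computes $\Psi$ using sums and products of nonnegative numbers, so polynomial precision suffices. We can thus choose each seed while increasing $\Psi$ by a factor of at most $1+1/N$.

At the end $\Psi\le3\Psi_0$, and a chain of $m$ occurring events contributes $2^m$. Since $N\ge W\ge E^{1000}$,
$$m\le\log(3W)+35NEW^{-1/60}\le NW^{-1/100}.\qquad∎$$

**Lemma 6.** Let $\mathcal B$ be a set of pairs $(\alpha,\beta)$ with $\alpha\ne\beta$ that contains no chain longer than $NW^{-1/100}$. Take disjoint nonempty intervals of $y$, labelled by cells in nondecreasing order, with at most $W$ intervals per label. Call an intact interval with label $\alpha$ *exceptional* if its twin crosses a cell boundary, or lies in a cell $\beta$ with $(\alpha,\beta)\in\mathcal B$. Then at most $2K$ intervals are exceptional.

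*Proof.* At most $N\le K$ twins cross a boundary. The other exceptional intervals define a bipartite graph with edges $(\alpha,\beta)$. Taking twins preserves order, so every matching in this graph is a chain. By König's theorem, it has a vertex cover of size at most $NW^{-1/100}$. Each vertex accounts for at most $W$ intervals, and $NW^{99/100}\le K$. ∎

When $N=1$ there are no exceptional intervals, and the uses of Lemma 5 below are omitted.

## 4. Recovering stable features

A *parsing* of a string is a sequence of $N$ possibly empty intervals $[u_\alpha,v_\alpha)$ with $u_1\le v_1\le u_2\le\dots\le v_N$.

**Proposition 7.** Let $\Omega=\{0,1\}^{O(\ell)}$, and let $\Lambda\le W$ be a power of two. Suppose both parties know efficiently computable maps $\Phi_1,\dots,\Phi_N$ from strings of length at most $3W$ to subsets of $\Omega$. Suppose these send the empty string to $\varnothing$ and satisfy
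$$|\Phi_\alpha(z)\triangle\Phi_\alpha(z')|\le\Lambda\,d(z,z').$$
Then, for every $x$, Alice can efficiently compute a message of $O(\Lambda K\ell)$ bits from which Bob efficiently finds all the sets $F_\alpha=\Phi_\alpha(x_\alpha)$. He also finds a parsing $J$ of $y$ with
$$\sum_\alpha|F_\alpha\triangle\Phi_\alpha(y[J_\alpha])|=O(\Lambda K).$$

*Proof.* It suffices to find $J$. Lemma 3, applied to the indicator vector of length $N|\Omega|$, then supplies the sets $F_\alpha$. If $N=1$, take all of $y$.

Assume $N>1$, and put
$$w=W/E,\qquad U=8\Lambda W,\qquad M=8\Lambda K=NU/E .$$
An *item* is a pair $(\alpha,f)\in[N]\times\Omega$. We consider parsings $J$ of $y$ whose intervals have length at most $2W$. We also consider *grid parsings* $I$ of $x$, whose intervals have length at most $3W$ and endpoints divisible by $w$. Their error sets are
$$Z(J)=\{(\alpha,f):f\in F_\alpha\triangle\Phi_\alpha(y[J_\alpha])\},$$
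$$X(I)=\{(\alpha,f):f\in F_\alpha\triangle\Phi_\alpha(x[I_\alpha])\}.$$
Since $|\Phi_\alpha(z)|\le\Lambda|z|$, a union $X(I)\cup X(I')$ has at most $U$ items in each cell.

**Step 1: replacing $y$ by $x$.** We claim that
$$\text{every }J\text{ has a grid parsing }I\text{ with }|Z(J)\triangle X(I)|\le M.\tag{1}$$

By (A2), the intervals $J_\alpha$ correspond to intervals of $x$, with $r_\alpha$ bursts each and $\sum r_\alpha\le K+2N\le3K$. The $\alpha$th of these has length at most $2W+\omega r_\alpha$. Truncating it to length at most $2W$ costs at most $r_\alpha$ more bursts. Rounding all endpoints down to multiples of $w$ costs at most $2wN=2K$ more. The total is at most $8K$ bursts, which proves (1).

Cutting $x$ at the cell boundaries and truncating the corresponding intervals of $y$ similarly gives a parsing $J^*$ with $|Z(J^*)|\le M$.

**Step 2: the hash tables.** There is one round for each $g=1,2,4,\dots,E$. Fix $g$, and put $\rho=g/E$ and $Q=N/g$.

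Divide the cells into $g$ consecutive groups of $Q$ cells, and write $\alpha=(i,a)\in[g]\times[Q]$. Index the permutations $\pi_u$ of Lemma 4 by $u\in\mathbb F_D$, and embed $[g]$ in $\mathbb F_D$. For $s=(s_1,s_2)\in\mathbb F_D^2$, define
$$b_s(i,a)=\pi_{s_1+is_2}(a),\qquad \kappa(\alpha,\beta)=\Pr_s[b_s(\alpha)=b_s(\beta)].$$
The diagonal blocks of the matrix $\kappa$ are identities. By pairwise independence, its other blocks equal $A^{\mathsf T}A$. So a nonnegative vector $z$, with blocks $z^{(1)},\dots,z^{(g)}$, satisfies
$$z^{\mathsf T}\kappa z\le\|z\|_2^2+\Big\|A\sum_iz^{(i)}\Big\|_2^2\le2\|z\|_2^2+\frac{\|z\|_1^2}{Q}.\tag{2}$$

Each $\pi_u^{-1}\pi_{u'}$ is a union of at most $D^2$ increasing partial maps. Hence the pairs $(\alpha,\beta)$ with $\kappa(\alpha,\beta)>0$, including the diagonal, are covered by $R\le2E^2D^4$ increasing partial maps of $[N]$. Our choice of $W$ gives $2RE\le W^{1/100}$.

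Put $m=2^{18}\rho U$. Give each cell a seed $\xi_\alpha$ of $O(\ell)$ bits specifying a 4-wise independent uniform hash
$$f\longmapsto(\sigma,s,j)\in[1/\rho]\times\mathbb F_D^2\times[m/D^2].$$
A random cubic polynomial over a binary field, with truncated output, suffices. The item $(\alpha,f)$ is *sampled* if $\sigma=1$. Its *bucket* is then $(s,j,b_s(\alpha))$. There are $mQ=2^{18}M$ buckets.

Let $S$ be the set of sampled items. For a set $X$ of items, define
$$\operatorname{def}(X)=|X\cap S|-\#\{\text{buckets occupied by }X\cap S\}.$$
Adding an item increases $\operatorname{def}$ by $0$ or $1$. At most $2\operatorname{def}(X)$ items of $X\cap S$ share their bucket with another.

**Step 3: choosing the seeds.** Alice can efficiently choose seeds so that, for all grid parsings $I,I'$:

- **(P1)** $|X(I)\cap S|\ge\rho|X(I)|-M$.
- **(P2)** If $X=X(I)\cup X(I')$ and $\rho|X|\le400M$, then $\operatorname{def}(X)\le3M$.

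For a cell $\alpha$ and a choice of $I_\alpha$, consider the event that the number of sampled items of $X(I)$ in that cell is more than $U^{2/3}$ below its mean. By Chebyshev's inequality it has probability at most $U^{-1/3}$. These events form one family.

Next fix cells $\alpha,\beta$ and intervals $I_\alpha,I'_\alpha,I_\beta,I'_\beta$. They determine the items of $X$ in both cells, say $z_\alpha$ and $z_\beta$ of them. Count the ordered pairs of distinct items, the first in cell $\alpha$ and the second in cell $\beta$, that are sampled and share a bucket. The mean of this count is at most $\rho^2z_\alpha z_\beta\kappa(\alpha,\beta)/m$.

Put $p=\rho/m\le1/U$. Indicators of pairs with no common item are independent. Two indicators with both items in common have joint expectation at most $p$. With exactly one item in common, it is at most $p^2$. So the variance is at most
$$2U^2p+4U^3p^2\le6U.$$
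The event that the count exceeds its mean by more than $U^{2/3}$ thus has probability at most $6U^{-1/3}$. These events form one family for each of the $R$ increasing maps.

Index all events by their cells and by their interval endpoints divided by $w$, and apply Lemma 5. For fixed $I,I'$, the relevant events of any one family form a chain. So at most $NW^{-1/100}$ of them occur.

The total shortfall in (P1) is now at most $NU^{2/3}+NW^{-1/100}U\le M$.

For (P2), discard the cells involved in relevant occurring events of the $R$ pair families. This removes at most $2RNW^{-1/100}U\le M$ items. By (2) and $\|z\|_2^2\le U|X|$, the number of colliding pairs that remain is at most
$$\frac{\rho^2}{m}\Big(2U|X|+\frac{|X|^2}{Q}\Big)+RNU^{2/3}\le\frac{800+400^2}{2^{18}}M+M\le2M.$$
This proves (P2).

Alice sends the seeds. For each bucket she also sends the parity of the number of sampled items $(\alpha,f)$ in it with $f\in F_\alpha$. A round costs $O(M+N\ell)=O(M)$ bits, and there are $O(\ell)$ rounds.

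**Step 4: halving the error.** Bob enters the round with a parsing $J$ whose error set $Z=Z(J)$ satisfies
$$|Z|\le100M/\rho .$$
In the first round the empty parsing works. Adding the parity table of his own features to Alice's, he obtains the parity of $Z\cap S$ in every bucket.

For any parsing $J'$, with $Z'=Z(J')$, Bob can compute $Z\triangle Z'$, because the unknown sets $F_\alpha$ cancel. Call $J'$ *feasible* if $|Z\triangle Z'|\le200M/\rho$. Its *score* counts $+1$ for each sampled item of $Z\triangle Z'$ in an odd bucket, and $-1$ for each in an even bucket.

Bob finds a feasible parsing of maximum score. Both the score and $|Z\triangle Z'|$ are sums over cells. So this is a dynamic program whose state is the cell, the last endpoint and the accumulated value of $|Z\triangle Z'|$.

For feasible $J'$ we have $|Z\cup Z'|\le300M/\rho$. Then (1) and (P2) give $\operatorname{def}(Z\cup Z')\le5M$. Consider a sampled item of $Z\triangle Z'$ that is alone in its bucket among $(Z\cup Z')\cap S$. It scores $+1$ if it is in $Z$, and $-1$ if it is in $Z'$. At most $10M$ items are not alone, so
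$$\big|\operatorname{score}(J')-(|Z\cap S|-|Z'\cap S|)\big|\le20M .$$

The parsing $J^*$ is feasible. Comparing scores shows that the maximizer satisfies $|Z'\cap S|\le41M$. By (1) and (P1),
$$\rho|Z'|\le|Z'\cap S|+3M\le44M .$$
This is the invariant for the next round, in which $\rho$ doubles. The last round has $\rho=1$ and ends with error at most $44M=O(\Lambda K)$. ∎

## 5. Proof of Theorem 1

### 5.1 Reduction to a sketch

Write $f(j)=j\log(2n/j)$. If $f(k)+T\ge cn$, for a small absolute constant $c$, use the code of [4].

Otherwise let $k_0\ge k$ be least with $f(k_0)\ge T$. Since $f(j)\le2f(j-1)$ for $2\le j\le n$, we have $f(k_0)\le f(k)+2T$. In particular $n/k_0$ is large. Use the parameters of Section 2.2 with $\omega=\ell$. Note that $K\ell=O(f(k)+T)$.

Pad the message with zeros to length $NW$ and add a mask modulo two, obtaining $x$. Below we construct the mask and an $O(K\ell)$-bit sketch, which includes the description of the mask. The codeword consists of the first $n$ bits of $x$, followed by the sketch protected against $2T$ insertions and deletions by [4].

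The decoder cuts the received word after $n$ bits. This cut is within $T$ positions of the true boundary. The second part is therefore within $2T$ insertions and deletions of the protected sketch, which he recovers.

The first part arises from the first $n$ bits of $x$ by at most $k+1$ bursts of total length at most $2T$. Merge overlapping bursts and split long ones. This gives an alignment with at most $k+1+2T/\ell\le4k_0\le K$ bursts of width $\ell$. The decoder appends the last $NW-n$ bits of $x$, which he computes from the mask. He now holds a string $y$ as in Section 2.3, and it remains to recover $x$.

### 5.2 The mask

A *window* is an interval of length $\ell$. Put $s=\log\ell+1$. Following Gilbert [20], call a window an *anchor* if its word has the form $0^s1v1$, where $v$ does not contain $0^s$.

Two anchors cannot overlap. A uniform window is an anchor with probability at least $2^{-s-2}(1-\ell2^{-s})=1/(16\ell)$. Anchors starting at $\ell$ consecutive positions are mutually exclusive, so a uniform word of length $2\ell$ contains an anchor with probability at least $1/16$.

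Let $B=C_1\ell^2$, where $C_1$ is a large constant power of four. Divide each cell into *blocks* of length $B$. We arrange that:

- **(M1)** The windows within any one cell are distinct words.
- **(M2)** Every block contains at least $B/(64\ell)$ anchors.
- **(M3)** The set $\mathcal B$ of pairs of different cells with a common window word has no chain longer than $NW^{-1/100}$.

A cell's mask is the sum of two independent masks, each described by $O(\ell)$ bits.

The first lists the values of a random polynomial of degree at most three over $\mathbb F_{2^\ell}$ at $W/\ell$ distinct points. Two windows meet at most four field symbols, so their bits are jointly uniform. They agree with probability $2^{-\ell}$, even if they overlap. Thus (M1) fails in a given cell with probability at most $W^22^{-\ell}$.

The second lists the $B/(2\ell)$ vertices of a random walk on an explicit constant-degree expander with vertex set $\{0,1\}^{2\ell}$. It is repeated in every block of the cell. We use the expander Chernoff bound [17]: for any $[0,1]$-valued functions $f_i$, the sum $\sum_{i\le t}f_i(v_i)$ along such a walk deviates from its mean by $\delta t$ with probability at most $2e^{-\Omega(\delta^2t)}$. With $\delta=1/32$ and $C_1$ large, each block violates (M2) with probability at most $2^{-\ell}$.

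So at least half of each cell's seeds satisfy (M1) and (M2). List them, and let $\xi_\alpha$ be uniform on this list. Two different cells then share a window word with probability at most $4W^22^{-\ell}\le4W^{-2}$. Lemma 5 gives (M3). The seeds take $O(N\ell)=O(K\ell)$ bits.

### 5.3 Locating the anchors

Suppose $z$ has anchors with words $u_1,\dots,u_t$ at positions $p_1<\dots<p_t$. Put $u_0=\bot$ and $p_0=0$, and define
$$\Phi(z)=\{(u_{i-1},u_i,p_i-p_{i-1}):1\le i\le t\}.$$
A burst of width $\ell$ destroys at most two anchors and creates at most two. It therefore changes at most six triples.

Apply Proposition 7 with $\Lambda=8$, at a cost of $O(K\ell)$ bits. Bob obtains every $\Phi(x_\alpha)$ and a parsing $J$. By (M1), following the triples from $\bot$ reveals the word and position of every anchor within each cell.

For each anchor of $x_\alpha$, Bob chooses an occurrence of its word in $y[J_\alpha]$, if there is one. The choice is *correct* if it is the anchor's twin. All but $O(K)$ anchors receive a correct choice, for the following reasons.

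1. Only $O(K)$ anchors have no occurrence, by the guarantee on $J$.
2. The chosen occurrences are disjoint. By (A1), at most $2K$ are not intact.
3. By (M3) and Lemma 6, at most $2K$ are exceptional.
4. Every other chosen occurrence has its twin in cell $\alpha$. By (M1), that twin is the anchor itself.

### 5.4 Locating the blocks

Cut $x$ into its blocks. By (A2), each block $X$ is aligned to an interval $Y_X^*$ of $y$ with $r_X$ bursts, where $\sum_Xr_X\le2K$.

An anchor's *displacement* is the position of its chosen occurrence minus its position in $x$, or zero if there is no choice. Bob shifts the interval of $X$ by a median displacement of its anchors. This gives an interval $Y_X$ of length $B$ in $y$, where $y$ is extended by zeros if necessary.

Call $X$ *lost* if at least half of its anchors lack a correct choice. By (M2), there are $O(K\ell/B)$ lost blocks.

If $X$ is not lost, its median lies between two correct displacements. Each of these is within $\ell r_X$ of the displacement of the start of $X$. Hence:

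> **(3)** The start of $Y_X$ is within $\ell r_X$ of the start of $Y_X^*$. Their ends are within $2\ell r_X$ of each other.

In particular, if also $r_X=0$, then $Y_X$ is a copy of $X$. So Bob has a guess for $x$ that is wrong on $O(K)$ blocks.

### 5.5 Recovering the contents

Let $p_X$ be the least prime modulo which the distinct window words of $X$, read as integers, remain distinct. The product of their differences has at most $\ell B^2$ prime factors, so $p_X=\ell^{O(1)}$. Bob's guess gives him all but $O(K)$ of these primes, and one Hamming sketch gives him the rest.

Within $X$ and $Y_X$, define the *fingerprint* of an interval of length at least $\ell$ to be its first $\ell$ bits modulo $p_X$.

Put $b=\sqrt{B/\ell}=O(\sqrt\ell)$. We perform the following step for $L=B/b$ and then for $L=\ell$.

Suppose Bob's guess is wrong on $O(K)$ of the consecutive pieces of length $bL$. For each such piece, form one symbol from the fingerprints of its $b$ subpieces of length $L$. A symbol has $O(b\log\ell)=O(\ell)$ bits. So a Hamming sketch of $O(K\ell)$ bits gives Bob all these fingerprints.

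In each block $X$, Bob now matches as many length-$L$ pieces as possible, in order, to disjoint length-$L$ intervals of $Y_X$ with the same fingerprints. He does this by dynamic programming, and copies the matched intervals into a new guess.

Suppose $X$ is not lost, and put $r=r_X$. At most $2r$ pieces are not intact. By (3), the twin of an intact piece lies in $Y_X$ unless the piece is among the first or last $2r$. So the maximum matching misses at most $6r$ pieces.

Among the matched intervals, at most $3r$ extend outside $Y_X^*$, and at most $2r$ others are not intact. Every remaining interval copies an interval of $X$. By (M1) and the choice of $p_X$, its fingerprint determines its position in $X$, so the match is right.

The new guess is therefore wrong on at most
$$11\sum_Xr_X+O(K\ell/B)\cdot B/L=O(K)$$
pieces of length $L$.

After the step with $L=\ell$, one last Hamming sketch recovers $x$. We used a constant number of messages of $O(K\ell)$ bits, each computed efficiently from $x$ alone. This proves Theorem 1. ∎

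## 6. Proof of Theorem 2

If $n/k$ is bounded, Alice sends her whole string. Otherwise take $k_0=k$ and $\omega=1$, and let both parties append $NW-n$ zeros. Now $x$ is arbitrary and cannot be masked.

### 6.1 Fingerprints

For each cell choose a prime $p_\alpha$ among the first $W^7$ primes. Let $\varphi_\alpha(v)$ be the integer with binary expansion $1v$, reduced modulo $p_\alpha$.

Any two cells have at most $2W^2$ substrings, and at most $2W^5$ primes cause a collision among them. Restrict $p_\alpha$ to the primes for which $\varphi_\alpha$ is injective on the substrings of $x_\alpha$.

Let $\mathcal B$ contain $(\alpha,\beta)$, for $\alpha\ne\beta$, if $\varphi_\alpha$ has a collision among the substrings of $x_\alpha$ and $x_\beta$. This has probability at most $4W^{-2}$. By Lemma 5, Alice chooses the primes so that Lemma 6 applies to $\mathcal B$. She sends them.

### 6.2 A hierarchy of words

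We use overlapping locally consistent parsing, in the style of Sahinalp and Vishkin [19]. It rests on deterministic coin tossing [18], in the following form.

Consider sequences of words of length at most $3W$ in which adjacent words differ. There are a radius $q=O(\log^*W)$, with $q\ge1$, and an efficient rule that decides from $2q+1$ consecutive words whether to *mark* the middle one. Among positions with a full neighbourhood, no two adjacent ones are marked, and any three consecutive ones include a mark.

We define sets of words $\mathcal W_h$, in each of which no word is a proper substring of another. An occurrence of a word of $\mathcal W_h$ is a *level-$h$ node*. The level-$h$ nodes in a string are then ordered, with both endpoints strictly increasing.

Start with $\mathcal W_0=\{0,1\}$. A word belongs to $\mathcal W_{h+1}$ if it begins and ends with level-$h$ nodes and its sequence of level-$h$ nodes, its *constituents*, has a prescribed form. We use three forms cyclically:

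1. *Link:* exactly two nodes.
2. *Run:* nodes with words $a^-,a,\dots,a,a^+$, with at least one $a$ and $a^-\ne a\ne a^+$.
3. *Mark:* exactly $2q+1$ nodes, the middle one marked.

No instance of a form properly contains another, so the substring condition is preserved. Consecutive run nodes have different first constituents, so the marking rule applies to them.

By induction, consecutive nodes of one level overlap or abut. So a node is covered by its constituents. Consecutive equal links have a constant offset, determined by their word. The number of nodes at least halves every three levels, so there are none at some level $H=O(\ell)$.

**Lemma 8.** Put $P=2q+7$. Each position lies in at most $P$ nodes of each level. The nodes containing it can be partitioned into at most $P^2$ *nests*. A nest has at most one node per level, and its nodes increase by inclusion with the level.

*Proof.* Suppose a position lies in $c$ nodes before a link step. It then lies in at most $c+1$ links, $c+3$ run nodes and $(c+2q+4)/2$ mark nodes. Inductively $c\le2q+4$, which proves the first claim.

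Give a node containing the position type $(i,j)$ if its endpoints are the $i$th left endpoint and the $j$th right endpoint of its level, counted outwards from the position. Every endpoint counted belongs to a node containing the position, so $i,j\le P$. The sets of left and right endpoints shrink as the level rises. So each type is a nest. ∎

### 6.3 The dictionary

Let $\operatorname{occ}(v,z)$ be the number of occurrences of $v$ in $z$. Define
$$\mathcal D(z)=\{(h,v):h\ge1,\ v\in\mathcal W_h,\ \operatorname{occ}(v,z)>h/P^2\}.$$

**Lemma 9.** One edit changes at most $2P^5$ entries of $\mathcal D(z)$.

*Proof.* All occurrences destroyed by the edit contain a common position. If $(h,v)$ leaves the dictionary, then $v$ occurs as a node at that position, and
$$0<\operatorname{occ}(v,z)-h/P^2\le P .$$
Occurrence counts do not increase up a nest. So this quantity falls by at least $1/P^2$ at each step, and each nest loses at most $P^3$ entries. Entries that appear are counted by reversing the edit. ∎

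Describe an entry by the fingerprints and offsets of its constituents, abbreviating a run by its length and common offset. Split this description into $O(P)$ features of $O(\ell)$ bits, each tagged by $h$, $\varphi_\alpha(v)$ and an index. Proposition 7 applies with $\Lambda=O(P^6)$.

The constituents of an entry are letters or entries, since they occur at least as often and have a lower threshold. So Bob reconstructs $\mathcal D_\alpha=\mathcal D(x_\alpha)$ level by level. From now on, both letters also count as dictionary entries, at level zero.

### 6.4 Segments

Fix $\mathcal D_\alpha$. In any string $z$, call a node *rare* if it is not in $\mathcal D_\alpha$ but every lower-level node inside it is. This depends only on its level and word. A nest has at most one rare node, so an edit destroys or creates $O(P^2)$ rare nodes.

Cut $z$ after the first letter of every rare node, obtaining *segments*. Label a segment by its length, its fingerprint, and the fingerprint of the shortest rare node causing the cut at its start. Use a special tag for the first segment, and add start and end labels to the sequence.

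An edit changes the label sequence by $O(P^2)$ insertions and deletions. For $z=x_\alpha$, each label occurs at most $H'=\lceil H/P^2\rceil$ times, because rare words are below the dictionary threshold.

Bob learns the label sequence of $x_\alpha$ from two more uses of Proposition 7. In both, the empty string has no features.

First use the set of pairs of consecutive labels, with $\Lambda=O(P^2)$. Bob now knows the at most $H'$ possible successors of each label in $x_\alpha$.

Then, for each label in $z$, list the successors of its occurrences in order. Write each successor as its rank among the possible ones. Omit the list if it is longer than $H'$ or contains an impossible successor. A list has $O(H'\log\ell)$ bits, so it fits into $O(1+(\log\ell)/P^2)$ features, each tagged by the label and an index. An edit changes $O(P^2)$ lists, so here $\Lambda=O(P^2+\log\ell)$. Following the lists from the start label reconstructs the sequence.

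Bob now knows the position, length and fingerprint of every segment of $x$. Since $P=O(\log^*\ell)$, the cost so far is $O(K\ell\log\ell)$ bits.

### 6.5 Filling the segments

In cell $\alpha$, a *phrase* is a substring of $vvv\cdots$ of length at most $W$, where $v$ is a nonempty prefix of a dictionary word. Given the dictionary, a phrase has an $O(\ell)$-bit description. Substrings of phrases are phrases.

**Lemma 10.** Every segment is a concatenation of $O(PH)$ phrases.

*Proof.* Every node inside a segment is in the dictionary. Otherwise a counterexample of lowest level would be rare, and would cause a cut inside the segment.

Within the segment, consider the level-$h$ nodes that are not constituents of any level-$(h+1)$ node. At a link step there is at most one. At a mark step there are at most $2q+2$. At a run step they lie in the first and last runs, and each of these runs spans a phrase. There are no nodes at level $H$, so over all levels these $O(PH)$ phrases cover the segment. ∎

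We maintain a partition of $x$ into pieces whose positions, lengths and fingerprints Bob knows. Initially the pieces are the segments.

In each round, Bob matches as many pieces as possible, in order, to disjoint intervals of $y$ with the same length and fingerprint. He uses $\varphi_\alpha$ for pieces in cell $\alpha$.

By (A1), at most $2K$ pieces are unmatched, and at most $2K$ matched intervals are not intact. By Lemma 6, at most $2K$ are exceptional. Every other match is right, by the definition of $\mathcal B$ and injectivity within a cell. So Bob has correct guesses for all but $6K$ pieces.

Associate to each piece an $O(\ell)$-bit symbol, determined by its contents and its cell's dictionary and prime:

- If the piece is a phrase, the symbol describes it.
- Otherwise split it at the middle of its greedy decomposition into phrases. The symbol gives the splitting position and the two new fingerprints.

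One Hamming sketch of $O(K\ell)$ bits gives Bob all these symbols.

The greedy decomposition is shortest, because phrases are closed under substrings. Each round therefore halves, rounding up, the number of phrases needed for each piece. After $O(\log(PH))=O(\log\ell)$ rounds, Bob knows $x$.

All partitions and sketches depend only on $x$, so Alice sends everything in one message of $O(K\ell\log\ell)$ bits. This proves Theorem 2. ∎

## 7. What remains open

Theorem 1 settles the order of redundancy, but its constants and running-time exponent are very large. Theorem 2 is a factor $\log\log(n/k)$ from optimal. Removing that factor would give systematic codes of optimal order.
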